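\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\un}{\mathbf{1}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Mot}{\operatorname{\bf Mot}}
\newcommand{\Chow}{\operatorname{\bf Chow}}
\newcommand{\DM}{\operatorname{\bf DM}}
\newcommand{\eff}{{\text{\rm eff}}}
\newcommand{\gm}{{\text{\rm gm}}}
\newcommand{\num}{{\text{\rm num}}}
\renewcommand{\o}{{\text{\rm o}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
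\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\begin{document}
\title[Divisibility by the Lefschetz motive]{Integral divisibility by the Lefschetz motive: cubic hypersurfaces and idempotents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
With rational coefficients, the non-Tate part of the motive of a cubic $n$-fold is divisible by a power of the Lefschetz motive whose exponent grows at least like $\sqrt n$. We show that, with integer coefficients and for a very general complex cubic, the best exponent is $O(\log^* n)$, where $\log^*$ is the iterated logarithm. The obstruction is $2$-torsion in a Chow group of cycles of dimension $O(\log^* n)$, over an extension of $\C$. We also show that integral effective motives modulo the Lefschetz ideal do not in general form a pseudo-abelian category, which answers a question of Kahn and Sujatha.
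\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

In \cite{KS}, Kahn and Sujatha obtain birational motives from effective Chow motives in two steps. They divide by the ideal $\sL$ generated by the Lefschetz motive $\bL$, and then split idempotents. With rational coefficients, the usual conjectures on algebraic cycles predict the effect of both steps. This paper is about what happens with integer coefficients, the case which matters for rationality questions.

Let $X\subset \P^{n+1}_\C$ be a smooth hypersurface. One may ask for which $w$ there is an isomorphism
\begin{equation}\label{eq0}\tag{$D_w$}
h(X)\simeq \un\oplus\bL\oplus\dots\oplus\bL^{w}\oplus (N\otimes\bL^{w+1}),\qquad N \text{ effective.}
\end{equation}
Condition $(D_0)$ says that the birational motive of $X$ is trivial, that is, that $X$ has a decomposition of the diagonal. Rationally it holds for all Fano hypersurfaces \cite[\S 3.5]{KS}. Integrally it is now known to fail for very general hypersurfaces of every positive dimension, by Hotchkiss \cite{Hot} in degree $\ge 5$ and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} in degree $4$. This leaves cubics, for which failure is known when $n=3$ by Engel, de Gaay Fortman and Schreieder \cite{EGFS}.

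For a cubic, Esnault, Levine and Viehweg \cite{ELV} proved that the groups $CH_i(X)\otimes\Q$, $i\le w$, are reduced to $\Q$ as soon as $\binom{w+3}{2}\le n+1$. By the Bloch--Srinivas argument, this gives \eqref{eq0} rationally for $w$ up to about $\sqrt{2n}$; Hodge theory predicts it up to about $n/3$. Our main result is that the integral statement breaks down almost at once. Write $\log^* n$ for the number of times one must apply $\log_2$ to $n$ to get a number $\le 1$.

\begin{thmone} There is a constant $C$ with the following property. Let $n$ be large enough, let $X\subset\P^{n+1}_\C$ be a cubic whose coefficients are algebraically independent over $\Q$, and let $w$ be an integer with
\[C\log^* n\le w\le n^{1/35}.\]
a) There are an extension $K/\C$ and a $w$-plane in $X_K$ whose class in $CH_w(X_K)/2$ does not come from $CH_w(X)/2$.\\
b) The group $CH_w(X_K)$ contains an element of order $2$.\\
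c) Condition \eqref{eq0} fails with integer coefficients.
\end{thmone}

We do not reach $w=0$. In particular, the stable rationality of very general cubics of dimension $\ge 4$ is not decided here.

Our second result concerns the splitting of idempotents. Kahn and Sujatha ask whether this step is needed \cite[\S 4, Question (2)]{KS}. They show that it is not when the coefficients contain $\Q$, provided a nilpotence conjecture holds, and leave the integral case open \cite[\S 4.4]{KS}. Let $Q_8$ be the quaternion group and $C_{15}$ the cyclic group of order $15$.

\begin{thmtwo} Let $F$ be a field of characteristic $0$ which has a Galois extension with group $Q_8\times C_{15}$, for example $\Q$ or $\C(t)$. Let $A$ be a subring of $\Q$ with $1/2\notin A$, and let $\sim$ be an adequate equivalence relation at least as fine as numerical equivalence. Then $\Mot^\eff_\sim(F,A)/\sL_\sim$ is not pseudo-abelian. More precisely, the map
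\[K_0(\Mot^\eff_\sim(F,A))\to K_0(\Mot^\o_\sim(F,A))\]
is not surjective.
\end{thmtwo}

It follows that $K_{-1}(\DM^\eff_\gm(F,\Z))\ne 0$ (Corollary \ref{cneg}).

Here is the plan. Section \ref{s1} collects the results we quote. In Section \ref{s2} we detect a $w$-cycle on an affine variety with equation
\[\sum_j x^{c_j}z_j^2+t\sum_j x^{\mu_j}+\sum_{l=1}^w\lambda_lu_l=1,\]
where the monomials in $x$ are distinct modulo squares. We then have to degenerate an open subset of $X$ to such a variety, keeping $w$ small. Each term $\lambda_lu_l$ can impose one quadratic relation on the coordinates. Each square can impose a relation too, without increasing $w$, but only if it can be rewritten in degree $3$ by means of the earlier relations. Section \ref{s3}, the heart of the paper, shows that a bounded number of relations of the first kind is enough to increase exponentially the number of available relations of the second kind. Iteration produces the function $\log^*$. Theorem 1 is proven in Section \ref{s4}. Theorem 2 is proven in Section \ref{s5}, which is independent of Sections \ref{s2}--\ref{s4}.

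The use of degenerations in these questions is due to Voisin \cite{Voi} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. Pairing cycles with a symbol which is killed at the boundary by a Pfister form is the method of Schreieder \cite{Sch}, whose source is the work of Colliot-Th\'el\`ene--Ojanguren \cite{CTO}. Degenerations of affine open subsets appear in Lange--Zhang \cite{LZ}. Section \ref{s2} is an adaptation of these ideas, and we claim no novelty for the general principle of replacing several equations by one anisotropic sum of squares. Section \ref{s5} combines the invariant of tori due to Voskresenski\u{\i} and Colliot-Th\'el\`ene--Sansuc \cite{CTS} with a $2$-adic variant of Serre's rational representation of $Q_8\times C_3$ which is not a virtual permutation representation \cite[\S 13.1]{Ser}.

\section{Review of motives and symbols}\label{s1}

All fields have characteristic $0$.

\subsection{Motives}\label{s1.1} We use the covariant conventions of \cite{KS}. The ideal $\sL_\sim$ of $\Mot^\eff_\sim(F,A)$ consists of the morphisms factoring through some $N\otimes\bL$, and $\Mot^\o_\sim(F,A)$ is the pseudo-abelian envelope of the quotient. For rational equivalence and $A=\Z$, these categories are written $\Chow^\eff(F)$ and $\Chow^\o(F)$. By \cite[\S\S 2.3, 2.4]{KS},
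\[\Hom(h^\o(X),h^\o(Y))=CH_0(Y_{F(X)})\]
for smooth projective varieties $X,Y$. The closure of the graph of a rational map corresponds to the image of the generic point, and this is compatible with the composition of dominant rational maps.

\subsection{Chow groups}\label{s1.2} We use the specialisation map from the Chow groups of the generic fibre to those of the special fibre, for a scheme of finite type over a discrete valuation ring \cite[\S 20.3]{Ful}. It does not require properness. We also use localisation and homotopy invariance for higher Chow groups \cite{Blo}.

The case of \cite{ELV} that we need is the following. If $X\subset\P^{n+1}$ is a cubic over an algebraically closed field and $\binom{w+3}{2}\le n+1$, then $CH_w(X)\otimes\Q=\Q$. By a transfer argument, $w$-cycles of degree $0$ on such a cubic are torsion over any field.

\subsection{Symbols} Write $k_d(L)=K_d^M(L)/2$. If $L$ is the function field of a curve over $K$, one has the reciprocity law
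\[\sum_v N_{K(v)/K}\,\partial_v\beta=0\qquad (\beta\in k_{d+1}(L)),\]
where $v$ runs through the discrete valuations of $L/K$ \cite[\S 7.4]{GS}. Suppose that $-1$ is a square in a field $L$. If the Pfister form $\bigotimes_{i=1}^d\langle 1,x_i\rangle$ is isotropic, then $\{x_1,\dots,x_d\}=0$ in $k_d(L)$ \cite{EL}.

\begin{lemma}\label{lmin} Let $\langle a_1,\dots,a_r\rangle$ be anisotropic over a complete discretely valued field $(L,v)$ of residue characteristic $0$. Then $v(\sum a_jz_j^2)=\min_j v(a_jz_j^2)$ for all $z\in L^r$.
\end{lemma}

\begin{proof} Let $S$ be the sum, and suppose that the minimum is attained for $j=1$ and is less than $v(S)$. By Hensel's lemma, $1-S/a_1z_1^2=\rho^2$ for some unit $\rho$. Then $(\rho z_1,z_2,\dots,z_r)$ is a nonzero isotropic vector.
\end{proof}

\section{An affine model}\label{s2}

\subsection{Notation}\label{s2.1} Let $k_0$ be algebraically closed and let $k$ be an algebraic closure of $k_0(t)$. Let $M=\Z^d$ with $d\ge 1$, and let $T=\Spec k[M]$, with coordinates $x_1,\dots,x_d$. Take vectors $c_0=0,c_1,\dots,c_r$ and $\mu_1,\dots,\mu_h$ in $M$, with $r\ge 2$, such that
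\begin{enumerate}
\item[(i)] all these vectors are distinct modulo $2M$;
\item[(ii)] a linear form on $M$ which is $\ge 0$ on all the $\mu_j$ is zero.
\end{enumerate}
For $w\ge 1$, put
\begin{gather*}
g=\sum_{j=0}^r x^{c_j}z_j^2+t\sum_{j=1}^h x^{\mu_j}-1,\qquad U=\{g=0\}\subset T\times\A^{r+1},\\
V=\Big\{g+\sum_{l=1}^w\lambda_lu_l=0\Big\}\subset T\times\A^{r+1}\times\A^w_u\times\A^w_\lambda.
\end{gather*}
Let $K_0=k(x)(\zeta)$, where $\zeta^2=1-t\sum x^{\mu_j}$. Let $\eta\in U(K_0)$ be the point $(x;\zeta,0,\dots,0)$, and let
\[\Lambda_0=\{\eta\}\times\{0\}\times\A^w_\lambda\subset V_{K_0}.\]

\subsection{A nonconstant cycle}

\begin{lemma}\label{lboundary} Let $(L,v)$ be a complete discretely valued field containing $k$, with $v$ trivial on $k$ and valuation ring $O$. If $(x,z)\in U(L)$ does not lie in $U(O)$, then $\{x_1,\dots,x_d\}=0$ in $k_d(L)$.
\end{lemma}

\begin{proof} Suppose the symbol is nonzero, so that $\bigotimes\langle 1,x_i\rangle$ is anisotropic. By (i), and since $t$ is a square, the diagonal form with entries $x^{c_j}$ and $tx^{\mu_j}$ is a subform of it. Apply Lemma \ref{lmin} to the equation $g=0$: all the terms $x^{c_j}z_j^2$ and $x^{\mu_j}$ lie in $O$. By (ii), the $x_i$ are units. Hence the $z_j$ lie in $O$.
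\end{proof}

\begin{prop}\label{pmodel} The class of $\Lambda_0$ in $CH_w(V_{K_0})/2$ does not come from $CH_w(V)/2$.
\end{prop}

\begin{proof} The closed subset $\{u=0\}$ of $V$ is $U\times\A^w$. Its complement $V'$ is a torsor under a vector bundle of rank $w-1$ over $B\times\A^{r+1}$, where $B=T\times(\A^w-\{0\})$. Thus
\[CH_w(V',j)\simeq CH_{-r}(B,j)=0\qquad (j=0,1),\]
because $j-r<0$. Localisation gives an isomorphism $CH_0(U)\simeq CH_w(V)$, and likewise over $K_0$. So it suffices to prove that $[\eta]\in CH_0(U_{K_0})/2$ does not come from $k$.

Let $\alpha=\{x_1,\dots,x_d\}$. Send a closed point $y$ of $U_{K_0}$ to
\[N_{K_0(y)/K_0}\,\alpha(y)\in k_d(K_0).\]
This respects rational equivalence. Indeed, let $f$ be a nonzero rational function on an integral closed curve in $U_{K_0}$, and apply the reciprocity law to $\{f\}\cdot\alpha$. The valuations with a centre on the curve contribute the image of the divisor of $f$. The others contribute $0$, by Lemma \ref{lboundary} applied to the completions.

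The resulting map $CH_0(U_{K_0})/2\to k_d(K_0)$ kills the cycles defined over $k$, since $k_d(k)=0$. It sends $[\eta]$ to $\{x_1,\dots,x_d\}$. Now $K_0$ embeds over $k_0(x)$ into $\bigcup_j k_0(x)((t^{1/j}))$. The symbol is nonzero there, as one sees by specialising to $k_0(x)$ and taking $d$ successive residues.
\end{proof}

\section{Configurations}\label{s3}

\subsection{Definition} In this section the lattice $M=\Z^d$ comes with its basis, and will be enlarged by adjoining basis vectors. The \emph{class} of a vector is its image in $M/2M$. We put $R=\Z[M]=\Z[x_1^{\pm1},\dots,x_d^{\pm1}]$.

\begin{defn}\label{dconf} A \emph{configuration} consists of a lattice $M$, of vectors $c_1,\dots,c_r\in M$ with distinct nonzero classes, of a sequence $y_1,\dots,y_N$ in $R[z_1,\dots,z_r,s]$, and of a polynomial $G\in\Z[s^{\pm1}][Y_1,\dots,Y_N]$ of degree $\le 3$ in $Y$, subject to two conditions.
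\begin{enumerate}
\item Each $y_a$ is assigned one of three types:
\begin{itemize}
\item \emph{free}: $y_a=x_i$, and each $i$ occurs exactly once in this way;
\item \emph{tied}: $y_a=x^p+s^{e_a}z_j$ with $p\in M$ and $e_a\ge 1$, and each $j$ occurs exactly once in this way;
\item \emph{computed}: $y_a=q_a(y_1,\dots,y_{a-1})$, for a given polynomial $q_a$ of degree $\le 2$ with integer coefficients.
\end{itemize}
\item $G(y)\in\sum_j x^{c_j}z_j^2+sR[z,s]$.
\end{enumerate}
The \emph{size} is $N$ and the \emph{cost} is the number of computed terms. The classes of the $c_j$ are said to be \emph{used}. The reduction $\bar y_a$ of $y_a$ modulo $s$ lies in $R$, and the \emph{support} is
\[P=\{0\}\cup\{p\in M\mid x^p=\bar y_a\text{ for some }a\}.\]
We put $P_2=P+P$ and $P_3=P+P+P$.
\end{defn}

We shall start from the empty configuration and extend it step by step. To \emph{add} a vector is to extend the configuration so that this vector lies in the support. The cost and size of an operation are the amounts by which it increases those of the configuration. ``Bounded'' and $O(\ )$ always refer to absolute constants.

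\subsection{Elementary operations}\label{s3.2} We may adjoin a new basis vector, with a free term, at cost $0$. We may \emph{compute} any vector of $P_2$, at cost $1$. All other operations come from the next lemma.

\begin{lemma}\label{lbasic} Let $(p_j,c'_j)_{j\in J}$ be a finite family of pairs of vectors, where the $c'_j$ have distinct, nonzero, unused classes. Let $Y'=(Y'_j)_{j\in J}$ be new variables. Suppose given integer polynomials $q_1,\dots,q_h$ of degree $\le 2$ in $(Y,Y')$, and an integer polynomial $G'$ of degree $\le 3$, such that
\[G'\big(\bar y,Y',q_1(\bar y,Y'),\dots,q_h(\bar y,Y')\big)=\sum_{j\in J}x^{c'_j}(Y'_j-x^{p_j})^2\]
in $R[Y']$. Then we can add the $p_j$ by an operation of cost $h$ and size $|J|+h$, which uses the classes of the $c'_j$.
\end{lemma}

\begin{proof} Replace $s$ by $s^3$ in the given configuration, so that $y_a\equiv\bar y_a\pmod{s^3}$. Append the tied terms $y'_j=x^{p_j}+sz'_j$, then the computed terms $q_l(y,y')$. The value of $G'$ on the new sequence is congruent to $s^2\sum x^{c'_j}z_j'^2$ modulo $s^3$. So we may replace $G$ by $G+s^{-2}G'$.
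\end{proof}

When applying this lemma, we may treat each $x^p$ with $p\in P$ as having degree $\le 1$. Expanding $x^c(Y'-x^p)^2$, we get:

\begin{cor}\label{ctie} Suppose that $c\in P$ has a nonzero unused class, that $c+p\in P_2$ and that $c+2p\in P_3$. Then we can add $p$ by an operation of cost $0$ and size $1$, which uses the class of $c$.\qed
\end{cor}

We call this \emph{tying $p$ by $c$}.

To adjoin a \emph{unit} is to adjoin a basis vector $a$, compute $2a$ and $3a$, and tie $-a$ by $3a$. This uses only the class of $a$. To adjoin a \emph{marker} is to adjoin two units and to compute their sum $\theta$, as well as $-\theta$. These operations have bounded cost and size. If $M$ is the lattice before $\theta$ is adjoined, all classes in $\theta+M$ are nonzero and still unused afterwards.

For a set $A$ of basis vectors, let $B_j(A)$ be the set of integer combinations of $A$ of $\ell^1$-norm $\le j$. We say that $A$ is \emph{developed} if $B_8(A)\subset P$ and $A$ contains none of the units making up a marker.

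\subsection{Walks} The next lemma adds arbitrarily many vectors at bounded cost. Each new vector provides the class needed to tie the following one.

\begin{lemma}\label{lwalk} Let $A$ be developed. Let $p_0,\dots,p_L$ have distinct, nonzero, unused classes, with $\pm p_0\in P$ and $p_{i+1}-p_i\in B_4(A)$. After adjoining a marker $\theta$, we can add all the $p_i$ by $2L$ successive ties. These use only classes of the form $p_i$ and $\theta-p_i$.
\end{lemma}

\begin{proof} Put $\delta_i=p_{i+1}-p_i$. For $i=0,\dots,L-1$ we perform two ties.

First tie $p=\theta-p_i$ by $c=p_i$. Here $c+p=\theta$, and
\[c+2p=\begin{cases}\theta+\theta+(-p_0)&\text{if } i=0,\\ \theta+(\theta-p_{i-1})+(-\delta_{i-1})&\text{if } i>0\end{cases}\]
lies in $P_3$. Then tie $p=p_{i+1}$ by $c=\theta-p_i$. Here $c+p=\theta+\delta_i\in P_2$ and $c+2p=\theta+p_i+2\delta_i\in P_3$.
\end{proof}

A \emph{path} of length $L$ in a set $A'$ of basis vectors is a sequence $\gamma_1=0,\gamma_2,\dots,\gamma_L$ of distinct vertices of the cube $\{0,1\}^{A'}$, each adjacent to the next. Their classes are distinct. Paths exist whenever $L\le 2^{|A'|}$ (the Gray code).

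We order $\{1,\dots,L\}^2$ row by row, running through the rows in alternating directions, and call this the \emph{snake order}. Consecutive pairs are then neighbours in the grid.

\subsection{Translations} A walk uses as many classes as it provides. We now add vectors while keeping their classes available. Call an operation \emph{clean} if it uses no class of the lattice which existed before it.

\begin{lemma}\label{ltrans} Let $A$ be developed, and let $\gamma$ be a path of length $L\ge 2$ in $A'\subset A$, where $|A-A'|\ge 2\lceil\log_2L\rceil$. Let $\theta$ be a marker or a sum of two different markers, and put $\xi_i=\theta+\gamma_i$. For any $p_1,\dots,p_L\in P$, we can add the $p_i+\xi_i$ by a clean operation of bounded cost and of size $O(L^2)$.
\end{lemma}

\begin{proof} Adjoin markers $\sigma,\sigma'$. Choose paths $\gamma',\gamma''$ of length $L$ in two disjoint subsets of $A-A'$, and put $\alpha_i=\sigma+\gamma'_i$, $\beta_i=\sigma'+\gamma''_i$. Consider the eight families indexed by $\epsilon,\epsilon'\in\{0,1\}$:
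\begin{equation}\label{eqfam}
(\alpha_i+\epsilon\xi_i)_i,\qquad(\beta_i+\epsilon\xi_i)_i,\qquad(\alpha_i+\beta_j+\epsilon\xi_i+\epsilon'\xi_j)_{i\ne j}.
\end{equation}
These vectors, together with the $\alpha_i+\beta_i$, have distinct, nonzero, unused classes. Indeed, the coordinates along $\sigma$ and $\sigma'$ separate the three kinds, and those along $\gamma'$ and $\gamma''$ determine the indices. The values of $\epsilon,\epsilon'$ are then determined, because the $\xi_i$ have distinct nonzero classes.

Order the last four families by the snake order with the diagonal deleted. Two diagonal pairs are never neighbours, so consecutive pairs are at distance $\le 2$ in the grid. Hence in each of the eight families, consecutive vectors differ by an element of $B_4(A)$. The first vector of each family and its opposite can be computed at bounded cost. Eight applications of Lemma \ref{lwalk} therefore add all the vectors \eqref{eqfam}, and leave the classes of the $\alpha_i+\beta_i$ unused.

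Put $E_i=Y'_i-x^{\xi_i}x^{p_i}$. Since the vectors \eqref{eqfam} are now in $P$, the expressions
\[q_1=\sum_i x^{\alpha_i}E_i,\qquad q_2=\sum_i x^{\beta_i}E_i\]
have degree $\le 2$, and $x^{\alpha_i+\beta_j}E_iE_j$ has degree $\le 3$ for $i\ne j$. We conclude by Lemma \ref{lbasic} and the identity
\[q_1q_2-\sum_{i\ne j}x^{\alpha_i+\beta_j}E_iE_j=\sum_i x^{\alpha_i+\beta_i}E_i^2.\]
Every class that we used involves a new basis vector, so the operation is clean.
\end{proof}

\subsection{Products}

\begin{lemma}\label{lprod} Let $L\ge 2$ and let $A$ be developed, with $|A|\ge 6\lceil\log_2L\rceil$. For any $p_1,\dots,p_L,p'_1,\dots,p'_L\in P$, we can add all the $p_i+p'_j$ by an operation of bounded cost and of size $O(L^4)$.
\end{lemma}

\begin{proof} Adjoin markers $\theta,\theta'$. Choose paths $\gamma,\gamma'$ of length $L$ in disjoint subsets of $A$ with $\lceil\log_2L\rceil$ elements, and put $\xi_i=\theta+\gamma_i$, $\xi'_j=\theta'+\gamma'_j$. In the snake order, the $\gamma_i+\gamma'_j$ form a path of length $L^2$. Three applications of Lemma \ref{ltrans} add the vectors
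\[p_i+\xi_i,\qquad p'_j+\xi'_j,\qquad \xi_i+\xi'_j.\]
As these operations are clean, the classes of the $\xi_i+\xi'_j$ are still unused; they are distinct and nonzero. Put
\[q_1=\sum_ix^{p_i}x^{p_i+\xi_i},\qquad q_2=\sum_jx^{p'_j}x^{p'_j+\xi'_j}.\]
Lemma \ref{lbasic} now applies to the identity
\begin{multline*}
\sum_{i,j}x^{\xi_i+\xi'_j}Y_{ij}'^2-2\sum_{i,j}x^{p_i+\xi_i}x^{p'_j+\xi'_j}Y'_{ij}+q_1q_2\\
=\sum_{i,j}x^{\xi_i+\xi'_j}(Y'_{ij}-x^{p_i+p'_j})^2.
\end{multline*}
\end{proof}

\subsection{Iteration}

\begin{prop}\label{ptower} For every $m\ge 2$ there is a configuration of cost $O(\log^*m)$ and size $O(m^{16})$ which has a developed set with $m$ elements, and whose support contains $\pm a$ for every basis vector $a$.
\end{prop}

\begin{proof} If $m\le 300$, adjoin $m$ units and compute the ball of radius $8$ that they span. This has bounded cost and size.

If $m>300$, then $f(m)=\lceil30\log_2(2m+1)\rceil$ is less than $m$. By induction, take a configuration with a developed set $A$ of $f(m)$ elements. Lemma \ref{lprod} then applies for all $2\le L\le(2m+1)^4$.

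Adjoin a set $A^+=\{b_1,\dots,b_m\}$ of new basis vectors, and add the $2b_i$ by Lemma \ref{lprod}. Adjoin a marker $\theta$ and put $\xi_i=\theta+\gamma_i$, where $\gamma$ is a path of length $m$ in a subset of $A$ with $\lceil\log_2m\rceil$ elements. Add the $\xi_i$ and the $2b_i+\xi_i$ by Lemma \ref{ltrans}. For each $i$ we may now tie $p=-b_i$ by $c=2b_i+\xi_i$, since $c+p=b_i+\xi_i$ and $c+2p=\xi_i$. At this point $B_1(A^+)\subset P$.

Three more applications of Lemma \ref{lprod} add $B_2(A^+)$, $B_4(A^+)$ and $B_8(A^+)$; this is possible since $|B_4(A^+)|\le(2m+1)^4$. So $A^+$ is developed.

The passage from $f(m)$ to $m$ has bounded cost and size $O(m^{16})$. For $m$ large we have $f(f(m))\le\log_2m$. Hence there are $O(\log^*m)$ steps, and the total size is $O(m^{16})$.
\end{proof}

\section{Motives of cubic hypersurfaces}\label{s4}

\subsection{Choice of a configuration}\label{s4.1} Let $n$ be large and $m=\lfloor n^{1/17}\rfloor$. Take the configuration of Proposition \ref{ptower}, with its developed set $A$, and extend it in three steps.
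\begin{enumerate}
\item Adjoin a marker and apply Lemma \ref{ltrans} with $L=m$ and all $p_i=0$. This gives $\xi_1,\dots,\xi_m\in P$ with distinct, nonzero, unused classes.
\item Adjoin another marker $\theta$. Take a path $\gamma$ of length $2^m$ in $A$, start the walk of Lemma \ref{lwalk} along the $\theta+\gamma_i$, and stop after $\ell$ ties. The integer $\ell\in[0,2^m]$ will be chosen below.
\item Adjoin three units $a_1,a_2,a_3$.
\end{enumerate}
The cost is independent of $\ell$ and is at most $C\log^*n$ for an absolute constant $C$. This is the constant of Theorem 1.

Let $w$ be as in that theorem, so that $\binom{w+1}{2}\le m$. Append computed terms equal to $0$ until the cost is exactly $w$. The size is then $N=N_0+\ell$, where $N_0=O(m^{16})$ does not depend on $\ell$. Since $m^{16}=o(n)$ and $n\le2^m$, we can choose $\ell$ so that
\begin{equation}\label{eqdim}
N+\tbinom{w+1}{2}+w=n.
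\end{equation}

The classes of the $\xi_i$ are still unused. Choose $\binom{w+1}{2}$ of them, and denote by $Y_{(ij)}$, $1\le i\le j\le w$, variables $Y_a$ whose values $\bar y_a$ are the corresponding monomials. Let the $\mu_j$ be the vectors
\[a_1+a_2,\quad a_1+a_3,\quad a_2+a_3,\quad -a_1-a_2-a_3,\quad a+a_1,\quad -a+a_2,\]
where $a$ runs through the basis vectors other than $a_1,a_2,a_3$. They lie in $P_3$, so there is an integer polynomial $H$ of degree $\le3$ with $H(\bar y)=\sum x^{\mu_j}$.

The classes of the $\mu_j$ are distinct and unused, and differ from $0$ and from those of the $\xi_i$. A linear form which is $\ge0$ on the first four vanishes on $a_1,a_2,a_3$; if it is also $\ge 0$ on the others, it is zero. Thus conditions (i) and (ii) of \S\ref{s2.1} hold for the $\mu_j$ and for the list formed by $0$, the $c_j$ of the configuration and the chosen $\xi_i$.

\subsection{The degeneration}\label{s4.2} Let $k_0$ be a countable algebraically closed field of infinite transcendence degree, and let $k,g,V,K_0,\eta,\Lambda_0$ be attached to the above data as in \S\ref{s2.1}. We write $Z_0$ and $Z_{ij}$ for the variables of $g$ which correspond to the vector $0$ and to the chosen $\xi_i$.

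Let $Q_1,\dots,Q_w$ be the polynomials $Y_a-q_a(Y)$, for $y_a$ computed. For $e\ge 1$, put
\begin{align*}
\Phi_0&=G(Y)+Z_0^2+\sum_{i\le j}Y_{(ij)}Z_{ij}^2+tH(Y)-1,\\
\Phi&=\Phi_0+s^{-e}\sum_{l=1}^w\lambda_lQ_l(Y)+s\sum_{i\le j}Z_{ij}\lambda_i\lambda_j.
\end{align*}
By \eqref{eqdim}, $\Phi$ is a polynomial of degree $3$ in $n+1$ variables $(Y,Z,\lambda)$.

Introduce coordinates $(x,z,u)$ in place of $Y$ by setting
\begin{equation}\label{eqchange}
Y_a=x_i,\qquad Y_a=x^p+s^{e_a}z_j,\qquad Y_a=q_a(Y)+s^eu_l,
\end{equation}
according as $y_a$ is free, tied or the $l$-th computed term. Over $k((s))$, these triangular formulas identify $T\times\A^r\times\A^w$ with the open subset of $\A^N$ where the free variables are invertible. They give $Y_a\equiv y_a\pmod{s^e}$. Fix $e$ greater than the order of the pole of $G$ at $s=0$. By condition (2) of Definition \ref{dconf}, $\Phi_0$ has coefficients in $k[s]$ in the new coordinates, and
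\begin{equation}\label{eqphi}
\Phi_0\equiv g\pmod s,\qquad\Phi=\Phi_0+\sum_l\lambda_lu_l+s\sum_{i\le j}Z_{ij}\lambda_i\lambda_j.
\end{equation}

Let $\Phi'(Y,Z,\lambda)$ be a polynomial of degree $3$ whose coefficients, one for each monomial of degree $\le 3$, are algebraically independent elements of $k_0$. For $e'\ge1$, put
\[\Psi=\Phi+s^{e'}\Phi'.\]
The coefficients of $\Phi$ lie in $\Q(s,t)$, so those of $\Psi$ are algebraically independent over $\Q$. Let $X_\Psi\subset\P^{n+1}_{k((s))}$ be the corresponding cubic. In the coordinates $(x,z,u,Z,\lambda)$, the equation $\Psi=0$ defines a flat $k[[s]]$-scheme $\sV$. Its generic fibre is open in $X_\Psi$, and its special fibre is $V$.

\subsection{Lifting the plane}

\begin{lemma}\label{lplane} For $e'$ large, there is a $w$-plane $\Lambda$ in $X_\Psi$, defined over $K_0((s))$, whose restriction to the generic fibre of $\sV$ specialises to $\Lambda_0$.
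\end{lemma}

\begin{proof} By Hensel's lemma in the variable $Z_0$, the point $\eta$ lifts to a zero $\tilde\eta$ of $\Phi_0$ over $K_0[[s]]$, with the same $x$ and with $z=u=Z_{ij}=0$. By \eqref{eqphi}, $\Phi(\tilde\eta,\lambda)=0$ identically in $\lambda$.

The derivatives of $\Phi$ at $(\tilde\eta,\lambda)$ with respect to $Z_0$, $u_l$ and $Z_{ij}$ are respectively a nonzero constant, $\lambda_l$ plus a constant, and $s\lambda_i\lambda_j$. They span the polynomials of degree $\le2$ in $\lambda$, over $K_0((s))$. Since \eqref{eqchange} does not involve $\lambda$, the same holds for the derivatives with respect to $(Y,Z)$.

Consider the space of affine-linear maps $\phi$ from $\A^w_\lambda$ to the affine space with coordinates $(Y,Z)$. Map it to the space of polynomials of degree $\le3$ in $\lambda$ by
\[\phi\mapsto\Phi(\phi(\lambda),\lambda).\]
By the previous paragraph, the differential of this map at the constant map $\tilde\eta$ is surjective. We apply the implicit function theorem over the complete field $K_0((s))$. For $e'$ large it gives a map $\phi$ with $\Psi(\phi(\lambda),\lambda)=0$, whose coefficients are as close as we wish to those of $\tilde\eta$. Let $\Lambda$ be the closure of its graph.

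Let $x_i(\lambda)$ be the free coordinates of $\phi$. If $\phi$ is close enough to $\tilde\eta$, its coordinates $(x,z,u,Z)$ lie in $K_0[[s]][\lambda,\prod x_i(\lambda)^{-1}]$ and are congruent modulo $s$ to those of $\tilde\eta$. They define a closed subscheme of $\sV_{K_0[[s]]}$, flat over $K_0[[s]]$, with special fibre $\Lambda_0$.
\end{proof}

\subsection{Proof of Theorem 1} a) Put
\[\Omega=\bigcup_jk((s^{1/j})),\qquad K=\bigcup_jK_0((s^{1/j})).\]
Suppose that $[\Lambda]\in CH_w((X_\Psi)_K)/2$ comes from $\Omega$. Then for some $j$, its class over $K_0((s^{1/j}))$ comes from $k((s^{1/j}))$. Restrict this relation to the generic fibre of $\sV$ and specialise. By Lemma \ref{lplane}, we find that $[\Lambda_0]\in CH_w(V_{K_0})/2$ comes from $k$. This contradicts Proposition \ref{pmodel}.

The field $\Omega$ is algebraically closed and has the cardinality of the continuum. So there is an isomorphism $\Omega\simeq\C$ which takes the coefficients of $\Psi$ to those of $X$. This proves a).

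b) The scheme of $w$-planes in $X$ has a $K$-point, hence a $\C$-point $\Lambda_1$. As $\binom{w+3}{2}\le n+1$, the class $[\Lambda]-[\Lambda_1]$ is torsion by \S\ref{s1.2}. By a) it is not divisible by $2$, so its order is even.

c) We have $CH_w(\bL^i)=0$ for $i<w$, and $CH_w(N\otimes\bL^{w+1})=CH_{-1}(N)=0$ for $N$ effective. Hence \eqref{eq0} would imply $CH_w(X_K)\simeq\Z$, contradicting b).\qed

\section{On idempotents}\label{s5}

\subsection{An invariant of lattices} Let $\Gamma=Q_8\times C_{15}$, and let $\iota$ be the central involution of $Q_8$. Since $2$ has order $4$ modulo $15$, the ring $\Z_2[C_{15}]$ has exactly two factors $W_1,W_2$ on which $C_{15}$ acts faithfully. Each is unramified of rank $4$ over $\Z_2$. Let $\epsilon_1,\epsilon_2$ be the corresponding idempotents. For a $\Z_2[\Gamma]$-lattice $L$, put
\[d_i(L)=\operatorname{rk}_{\Z_2}\epsilon_i(1-\iota)L,\qquad\chi(L)=d_1(L)-d_2(L)\in\Z/16.\]
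The function $\chi$ is additive in short exact sequences.

\begin{lemma}\label{lchi} We have $\chi(L)=0$ in the following two cases:\\
a) $L=L_0\otimes\Z_2$ for a $\Z_{(2)}[\Gamma]$-lattice $L_0$;\\
b) $L$ is a direct summand of a permutation lattice.
\end{lemma}

\begin{proof} a) The part of $(1-\iota)L_0\otimes\Q$ which corresponds to the faithful characters of $C_{15}$ is a vector space over $\Q(\zeta_{15})$. Hence $d_1(L)=d_2(L)$.

b) For a subgroup $S$ of $\Gamma$, the module $\epsilon_i\Z_2[\Gamma/S]$ is zero unless $S\subset Q_8$, in which case it is $W_i[Q_8/S]$. This is a cyclic module over the local ring $W_i[Q_8]$, so it is indecomposable. By the Krull--Schmidt theorem, $\epsilon_iL$ is a direct sum of such modules. If $S\ne1$, then $\iota\in S$ and the module contributes $0$ to $d_i(L)$. If $S=1$, it contributes $16$.
\end{proof}

Let $\sS$ be the category of $\Z_2[\Gamma]$-lattices modulo the morphisms which factor through a permutation lattice. As a quotient of a Krull--Schmidt category, it is Krull--Schmidt, hence pseudo-abelian. Two lattices are isomorphic in $\sS$ if and only if they agree up to direct summands of permutation lattices. By Lemma \ref{lchi} b), we get a homomorphism
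\[\chi:K_0(\sS)\to\Z/16.\]

\subsection{The Picard functor}\label{s5.2} Let $F,A,\sim$ be as in Theorem 2, and let $E/F$ be Galois with group $\Gamma$. For an effective motive $N$, put
\[\Pi(N)=\Mot^\eff_\num(E,A)(N_E,\bL)\otimes_A\Z_2.\]
This is a contravariant additive functor to $\Z_2[\Gamma]$-lattices. It sends $h(Y)$ to the divisors on $Y_E$ modulo numerical equivalence, tensored with $\Z_2$. It sends $h(Y)\otimes\bL$ to the permutation lattice on the components of $Y_E$. Therefore it induces a functor from $\Mot^\o_\sim(F,A)$ to $\sS$, and a homomorphism
\[\chi\circ\Pi:K_0(\Mot^\o_\sim(F,A))\to\Z/16.\]
By Lemma \ref{lchi} a), this vanishes on the image of $K_0(\Mot^\eff_\sim(F,A))$.

\subsection{The counterexample} The field $\Q(\zeta_{15})$ contains $\sqrt{-3}$, so it splits Hamilton's quaternions. Let $Q_8$ act on $\Q(\zeta_{15})^2$ by its faithful irreducible representation, and let $C_{15}$ act faithfully by scalars. Choose a $\Gamma$-stable lattice $\hat T$ in this space. Then
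\begin{equation}\label{eqeight}
\chi(\epsilon_1(\hat T\otimes\Z_2))=8.
\end{equation}
Let $T$ be the $F$-torus of dimension $16$ with character lattice $\hat T$, and let $Y$ be a smooth projective equivariant compactification of $T$ \cite{CHS}. There is an exact sequence of $\Gamma$-lattices
\begin{equation}\label{eqtoric}
0\to\hat T\to D\to\Pic(Y_E)\to0,
\end{equation}
where $D$ is the permutation lattice on the boundary divisors. On a smooth projective toric variety, linear and numerical equivalence of divisors agree. So $\Pi(h(Y))=\Pic(Y_E)\otimes\Z_2$.

Choose $e\in\Z[C_{15}]$ with $e\equiv\epsilon_1\pmod8$ and $e\equiv0\pmod{15}$. Then $e^2=e+120e'$ for some $e'\in\Z[C_{15}]$. Being central in $\Z[\Gamma]$, the elements $e,e'$ define endomorphisms $\phi,\phi'$ of $T$. The first is an isogeny, which we view as a dominant rational self-map of $Y$.

\begin{prop}\label{pidem} a) The endomorphism $\phi_*$ of $h^\o(Y)$ in $\Chow^\o(F)$ is idempotent.\\
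b) We have $\Pi(\phi_*)=\epsilon_1$ in $\sS$.
\end{prop}

\begin{proof} a) Let $y\in T(F(Y))$ be the generic point. By \S\ref{s1.1}, we must show that $\phi(y)$ and $\phi^2(y)=\phi(y)\phi'(y)^{120}$ are rationally equivalent on $Y_{F(Y)}$. Since $[E:F]=120$, they are the images of the rational points $1$ and $\phi'(y)$ under the morphism
\[(R_{E/F}T_E)_{F(Y)}\to Y_{F(Y)},\qquad u\mapsto\phi(y)N_{E/F}(u).\]
The source is open in an affine space, because $T_E$ is split. Restricting to the line through the two points gives the claim.

b) The correspondence $\phi_*$ acts on $\Pic(Y_E)$ by pull-back of divisors. Since $\phi(T)\subset T$, this pull-back lifts to an endomorphism $\phi^*$ of $D$, equal to $e$ on $\hat T$. By \eqref{eqtoric}, $\phi^*-e:D\to D$ factors through a map $\Pic(Y_E)\to D$. Hence the endomorphism $\phi^*-e$ of $\Pic(Y_E)$ factors through $D$, and $\Pi(\phi_*)=e$ in $\sS$.

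Multiplication by $|\Gamma|$ on any lattice factors through a free module. So $8=0$ in $\sS$, and $e=\epsilon_1$ there.
\end{proof}

\begin{proof}[Proof of Theorem 2] Let $N$ be the image of the idempotent $\phi_*$ in $\Mot^\o_\sim(F,A)$. By Proposition \ref{pidem} b), $\Pi(N)$ is isomorphic in $\sS$ to $\epsilon_1(\Pic(Y_E)\otimes\Z_2)$. From \eqref{eqtoric}, \eqref{eqeight} and Lemma \ref{lchi} b), we get $\chi(\Pi(N))=8\ne0$ in $\Z/16$. By \S\ref{s5.2}, the class of $N$ does not come from $K_0(\Mot^\eff_\sim(F,A))$. In particular, $\phi_*$ does not split in $\Mot^\eff_\sim(F,A)/\sL_\sim$.
\end{proof}

\begin{cor}\label{cneg} For $F$ as in Theorem 2, $K_{-1}(\DM^\eff_\gm(F,\Z))\ne0$.
\end{cor}

\begin{proof} Let $\sD=\DM^\eff_\gm(F,\Z)$. By Voevodsky's cancellation theorem, $\sD(1)$ is a thick subcategory equivalent to $\sD$. Let $\sD^\o$ be the pseudo-abelian envelope of $\sD/\sD(1)$. The categories $\sD$ and $\sD^\o$ carry compatible bounded weight structures with hearts $\Chow^\eff(F)$ and $\Chow^\o(F)$, and have the same $K_0$ as these hearts \cite{Bon,BS}. In the localisation sequence
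\[K_0(\sD)\to K_0(\sD^\o)\to K_{-1}(\sD(1))\]
(see \cite[\S 2]{Sos}), the first map is therefore not surjective.
\end{proof}

Theorem 2 says nothing when $F$ is algebraically closed or when $2$ is invertible in $A$; we do not know the answer in these cases.

\begin{thebibliography}{99}
\bibitem{Blo} S. Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. {\bf 61} (1986), 267--304; \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. {\bf 3} (1994), 537--568.
\bibitem{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.
\bibitem{Bon} M. Bondarko, \emph{Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)}, J. K-Theory {\bf 6} (2010), 387--504.
\bibitem{BS} M. Bondarko, V. Sosnilo, \emph{Non-commutative localizations of additive categories and weight structures; applications to birational motives}, arXiv:1304.6059.
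\bibitem{CHS} J.-L. Colliot-Th\'el\`ene, D. Harari, A. Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. {\bf 23} (2005), 161--170.
\bibitem{CTO} J.-L. Colliot-Th\'el\`ene, M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. {\bf 97} (1989), 141--158.
\bibitem{CTP} J.-L. Colliot-Th\'el\`ene, A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 371--397.
\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 10} (1977), 175--229.
\bibitem{EL} R. Elman, T. Y. Lam, \emph{Pfister forms and $K$-theory of fields}, J. Algebra {\bf 23} (1972), 181--213.
\bibitem{EGFS} P. Engel, O. de Gaay Fortman, S. Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, preprint, 2025.
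\bibitem{ELV} H. Esnault, M. Levine, E. Viehweg, \emph{Chow groups of projective varieties of very small degree}, Duke Math. J. {\bf 87} (1997), 29--58.
\bibitem{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{GS} P. Gille, T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.
\bibitem{Hot} J. Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.
\bibitem{KS} B. Kahn, R. Sujatha, \emph{Birational motives, I: pure birational motives}, Ann. K-Theory {\bf 1} (2016), 379--440; arXiv:0902.4902.
\bibitem{LZ} J. Lange, G. Zhang, \emph{Torsion order and irrationality of complete intersections}, preprint, 2025.
\bibitem{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. {\bf 32} (2019), 1171--1199.
\bibitem{Ser} J.-P. Serre, \emph{Linear representations of finite groups}, Springer, 1977.
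\bibitem{Sos} V. Sosnilo, \emph{Theorem of the heart in negative $K$-theory for weight structures}, arXiv:1705.07995.
\bibitem{Voi} C. Voisin, \emph{Unirational threefolds with no universal codimension $2$ cycle}, Invent. Math. {\bf 201} (2015), 207--237.
\end{thebibliography}
\end{document}
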